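\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}\newcommand{\CV}{\mathcal V}
\newcommand{\RN}{\mathrm N}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\kk}{\mathsf k}\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Sel}{Sel}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
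\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quadratic Points and the Congruent Number Problem\\ over Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a totally real field in which some prime above $2$ has odd ramification index. We prove that the curve $ny^2=x^3-x$ over $F$ has analytic rank $r\le1$ if and only if its $2^\infty$-Selmer group has corank $r$. This gives a criterion in Legendre symbols for $n$ to be congruent over $F$. With a theorem of Smith, it shows that almost all $n$ of root number $-1$, and almost no $n$ of root number $+1$, are congruent over $F$. The proof applies to a large class of elliptic curves with full rational $2$-torsion. It rests on parity rules for quadratic points on Shimura curves, which we obtain from Hilbert modular forms modulo $2$ and from genus class numbers.
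\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a totally real number field. We call $n\in F^\times$ \emph{congruent over $F$} if the curve
$$E_n:\quad ny^2=x^3-x$$
has a point of infinite order over $F$. For $F=\BQ$ and $n>0$, this says that $n$ is the area of a right triangle with rational sides. One expects $n$ to be congruent whenever the root number $w(E_n)$ is $-1$, and almost never when it is $+1$.

Over $\BQ$, sufficient conditions in terms of Legendre symbols were found by Heegner \cite{He}, Monsky \cite{Mo} and Tian \cite{Ti}. Tian, Yuan and Zhang \cite{TYZ} obtained a general one by relating the analytic order of $\Sha$ to genus class numbers, and Smith \cite{Sm1} showed that it holds for a positive proportion of $n$. These criteria establish that the analytic rank is at most one. For this it is necessary that the corank $r_2$ of the $2^\infty$-Selmer group be at most one, so the best criterion of this kind is the converse implication. Over $\BQ$, the converse is due to Burungale--Tian \cite{BT1} in corank zero, and is contained in preprints of Kriz \cite{Kr} and of OpenAI \cite{OA1} in corank one. The preprints \cite{OA2,OA3} treat all elliptic curves over $\BQ$, together with the $2$-part of the BSD formula. The proofs use elliptic units or Kato's Euler system, which have no known counterpart over a general $F$. Our main result is the converse over totally real fields.

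\begin{thm}\label{cn}
Assume that some prime of $F$ above $2$ has odd ramification index; this holds if the degree or the discriminant of $F$ is odd. Let $n\in F^\times$ and $r\in\{0,1\}$. Then
$$r_2(E_n/F)=r\quad\Longleftrightarrow\quad \ord_{s=1}L(E_n/F,s)=r.$$
In that case $E_n(F)$ has rank $r$ and $\Sha(E_n/F)$ is finite.
\end{thm}

Put $s(n)=\dim_{\BF_2}\Sel_2(E_n/F)-2$. By $2$-descent, this number is computed from the Legendre symbols between the primes dividing $n$ and from their classes in a fixed ray class group. We order $F^\times/F^{\times2}$ by the norm of the discriminant of $F(\sqrt n)/F$.

\begin{cor}\label{density}
Let $F$ be as in Theorem \ref{cn}.
\begin{enumerate}
\item[(1)] If $s(n)=1$, then $n$ is congruent over $F$.
\item[(2)] Half of the curves $E_n$ have analytic rank $0$ and half have analytic rank $1$. Outside a set of density zero, $n$ is congruent over $F$ if and only if $w(E_n)=-1$.
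\end{enumerate}
\end{cor}

Complex multiplication plays no role in the proof. For any elliptic curve $E$, write $E_n$ for its quadratic twist by $n$.

\begin{thm}\label{main}
Let $E$ be a modular elliptic curve over a totally real field $F$. Assume:
\begin{enumerate}
\item[(a)] $E[2]\subset E(F)$;
\item[(b)] $[F:\BQ]$ is odd, or the automorphic representation of $E$ is square-integrable at some finite place;
\item[(c)] $\#E(\BF_q)\equiv4\pmod 8$ for some odd prime $q$ of good reduction.
\end{enumerate}
If $r_2(E/F)\le1$, then $\ord_{s=1}L(E/F,s)=\rank E(F)=r_2(E/F)$ and $\Sha(E/F)$ is finite.
\end{thm}

The plan of the proof is taken from \cite{OA1}; see also the account in \cite{BT2}. One places $E$ at a vertex of a large cube of quadratic twists, shows that the Heegner points at the other vertices are not too divisible by $2$, and recovers the missing vertex by congruences in a group ring. From the same source come the use of reduced Heegner points as theta coefficients, the contraction rule for Legendre symbols, and the ring class interpolation. The passage to integral weight modulo $2$ is due to Ono--Skinner \cite{OS}. No result of \cite{OA1,OA2,OA3,BT2} is used.

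Over $\BQ$, that argument starts from a lower bound for $2$-adic valuations which is supplied by Kato's classes and the Ferrero--Washington theorem. Our main new step is to prove such a bound with modular forms alone (Theorem \ref{rules}). We then treat both coranks by means of the quadratic points of \cite{TYZ}, carried over to Shimura curves. In the interpolation, a codimension argument takes the place of Kolyvagin derivatives (Proposition \ref{regular}).

\begin{remark}
Condition (b) says that $E$ is parametrized by a Shimura curve. By Katz \cite{Ka}, condition (c) fails only if some isogenous curve has a rational torsion subgroup of order divisible by $8$. It holds for every twist ramified at an odd prime of good reduction. We do not obtain the $2$-part of the BSD formula over $F$, and we prove nothing when $r_2\ge2$. Thus it remains open whether \emph{every} $n$ of root number $-1$ is congruent.
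\end{remark}

We use the following known results, for $E$ satisfying (a) and (b) and for its twists.
\begin{itemize}
\item One has $w(E)=(-1)^{r_2(E/F)}$ \cite{DD}.
\item There is a totally negative $\delta$ with $w(E_\delta)=-w(E)$. Take $\delta$ to be a square at every bad place, except, in even degree, at one square-integrable place, where the local sign can be changed \cite{Wa}.
\item Infinitely many twists with prescribed behavior at finitely many places have analytic rank at most one \cite{FH}.
\item Let $K/F$ be a CM extension with $w(E/K)=-1$, over which $E$ has no complex multiplication. A Heegner point formed with a test vector has infinite order if and only if $L'(E/K,1)\ne0$ \cite{YZZ}. In that case $E(K)$ has rank one and $\Sha(E/K)$ is finite \cite{Ne1}.
\end{itemize}
Together they give the implication from right to left in Theorem \ref{cn}.

\begin{proof}[Proof of Theorem \ref{cn} and Corollary \ref{density}]
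The curves $E_n$ are modular, since they have complex multiplication. The curve $y^2=x^3-x$ has conductor $2^5$, so inertia at $2$ acts irreducibly on its Tate modules, through a $2$-group. This persists over a tame extension of $\BQ_2$, which gives (b). As $F\cap\BQ(\zeta_8)=\BQ$, there are infinitely many primes $q$ of degree one with $\RN q\equiv3\pmod8$. For almost all of them $\#E_n(\BF_q)=\RN q+1$, which gives (c). So Theorem \ref{main} applies. If $s(n)=1$, then $r_2=1$ by the Cassels--Tate pairing.

Smith \cite[Theorem 2.14, Example 3.1]{Sm2} proves the following: if a curve over a totally real field has full rational $2$-torsion and no rational cyclic $4$-isogeny, then $r_2\le1$ for a density one set of its twists with any given local behavior at $2\infty$ and the bad places. This applies here because $-1$ and $2$ are not squares in $F$. Finally, by \eqref{root} below, changing the prescribed sign at one real place changes the root number. Hence each root number has density $1/2$.
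\end{proof}

The same argument proves Goldfeld's conjecture for every modular curve which satisfies (a) and (b) and has no rational cyclic $4$-isogeny. From now on $E$ is as in Theorem \ref{main}.

\section{Quadratic points and theta functions}

In this section we attach Heegner points to the twists of $E$, and identify their reductions with coefficients of ternary theta series.

\subsection{Legendre symbols}

Let $S$ be a finite set of places containing those above $2\infty$, the divisors of the different and the bad primes of $E$, such that the ring $O_S$ of $S$-integers is principal. Write
$V_S=\prod_{v\in S}F_v^\times/F_v^{\times2}$
additively, with the Hilbert pairing $\pair{\ ,\ }$. The image of $n\in F^\times$ in $V_S$ is its \emph{type}. The root number
\begin{equation}\label{root}
w(E_n)=\prod_{v\in S}w_v(E_n)\,(-1,n)_v
\end{equation}
depends only on the type. By class field theory, $O_S^\times/O_S^{\times2}$ embeds in $V_S$ as its own orthogonal complement. So an ideal of $O_S$ has at most one generator of a given type, up to squares of units. It has one exactly when its Artin symbol takes a certain value in the largest quotient of $G_{F,S}$ of exponent $2$. For $n\in O_S$, let $\RN n$ be the norm of $nO_S$ and $k(n)$ its number of prime factors.

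For coprime prime elements $\pi,\pi'$ of $O_S$, let $[\pi,\pi']\in\BF_2$ be the additive Legendre symbol of $\pi$ modulo $\pi'$. Then $[\pi,\pi']+[\pi',\pi]=\pair{\pi,\pi'}$. Accordingly, a \emph{graph} is a non-empty finite set of vertices $i$, with \emph{colors} $c_i\in V_S$ and symbols $[i,j]\in\BF_2$ for $i\neq j$, such that $[i,j]+[j,i]=\pair{c_i,c_j}$. Later the colors will have further coordinates, which do not enter the pairing. For a pair $e=\{i,j\}$, the \emph{flip} $\Gamma^e$ changes $[i,j]$ and $[j,i]$. The \emph{contraction} $\Gamma/e$ merges $i$ and $j$, adding their colors and their symbols with the other vertices.

Prime elements $\pi_i$, or their product, \emph{realize} $\Gamma$ if they have these types and symbols. By Dirichlet's theorem every graph can be realized, one prime at a time, with prescribed symbols at finitely many further primes.

\subsection{Quadratic points}\label{points}

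Let $F_S$ be the product of the completions at the finite places of $S$, and fix $\xi\in F_S^\times$. An \emph{index} is a pair $(m,s)$ with $m\in O_S$ totally positive, $s\in F_S^\times$ and $m=\xi s^2$. Put $K_m=F(\sqrt{-m})$, with quadratic character $\chi_m$.

Let $A$ be a twist of $E$ with good reduction outside $S$ and with $w(A/K_m)=-1$. Write $a_q$ for its Frobenius traces. By (a),
\begin{equation}\label{four}
a_q\equiv1+\RN q\pmod4\qquad(q\notin S).
\end{equation}
The local root numbers determine a quaternion algebra $B$ containing every $K_m$, split outside $S$ and at exactly one real place \cite[Chapter 1]{YZZ}. Let $B^0$ be its trace zero part, and fix $y_S\in B^0\otimes F_S$ of norm $\xi$. Let $X$ be the Shimura curve of $B^\times/F^\times$ of level $U_S\prod_{q\notin S}\mathrm{PGL}_2(O_q)$, with $U_S$ small and torsion-free. Choose $\varphi:X\to A$, normalized by the Hodge class, which is a pure tensor and a test vector for the torus of $y_S$ at the finite places of $S$. Replacing $\varphi$ by a multiple, we assume that $T_q\varphi=a_q\varphi$ for all $q\notin S$. We also assume that $\varphi$ is divisible by an integer which kills the torsion of $A$ over all quadratic extensions of $F$.

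Consider the pairs $(y,g)$, with $y\in B^0$ of norm $m$ and $g\in\widehat B^\times$, such that $g^{-1}yg$ is integral outside $S$ and $U_S$-conjugate to $sy_S$ at $S$. Take them modulo $B^\times$, the center and the level. Let $Z(m,s)$ be the sum of the CM points $[z_y,g]$, where $z_y$ is the fixed point of $y$ with eigenvalue $i\sqrt m$. Define the \emph{quadratic point}
$$P(m,s)=\varphi(Z(m,s))\in A(K_m).$$

Suppose that $m$ is square-free. Then $Z(m,s)$ is a single orbit of $\widehat K_m^\times$. Changing the sign of $s_v$ replaces $\varphi$ by its translate under the normalizer of the local torus. That normalizer acts by a sign on the line of local toric functionals. Hence
\begin{equation}\label{sign}
P(m,\zeta s)=\varepsilon(\zeta)P(m,s),\qquad\zeta\in\mu_2(F_S),
\end{equation}
for a character $\varepsilon$ independent of $m$. We write $P(m)$ when the sign does not matter.

Next fix $K=K_m$. Let $n$ be square-free with all prime factors split in $K$. Translate a point of $Z(m,s)$ by $\left(\begin{smallmatrix}1&1/\pi_q\\0&1\end{smallmatrix}\right)$ at each $q\mid n$, in an integral basis diagonalizing $K_q$, and apply $\varphi$. This gives a point $x_n$ of conductor $n$, and for $q=\mathfrak q\bar{\mathfrak q}\nmid n$,
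\begin{equation}\label{norm}
\mathrm{Tr}\,x_{nq}=(a_q-\Fr_{\mathfrak q}-\Fr_{\bar{\mathfrak q}})\,x_n.
\end{equation}
If $n$ has type $0$, let $y_n\in A_n(K)$ be the trace of $x_n$ against the character of $K(\sqrt n)/K$. The Gross--Zagier formula \cite[Theorem 1.2]{YZZ} gives
\begin{equation}\label{GZ}
\widehat h(P(m))=c\,(\RN m)^{1/2}L'(A/K_m,1),\qquad
\widehat h(y_n)=c_K\,\RN n\;L'(A_n/K,1),
\end{equation}
with positive constants independent of $m$ and of $n$ respectively. Indeed, the local factors at $S$ are fixed. At $q\notin S$, divide the normalized toric integral by the squared volume of the stabilizer of the point. The result is $(\RN q)^{1/2}$ if $q\mid m$, is $\RN q$ if $q\mid n$, and is $1$ otherwise \cite{CST}.

For a point $P$ of infinite order in a Mordell--Weil group of rank one, let $i(P)$ be the $2$-adic valuation of the index of $\BZ P$ modulo torsion.

\subsection{Theta functions}

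Fix a character $\varepsilon$ of $\mu_2(F_S)/\{\pm1\}$. A \emph{theta function} is a finite sum of functions
\begin{equation}\label{theta}
a(m,s)=\sum_{y\in L,\ Q(y)=m}\Phi(s^{-1}y)
\end{equation}
on indices. Here $(L,Q)$ is a totally positive unimodular ternary $O_S$-lattice of square determinant, and $\Phi$ is a rational Schwartz function on $L\otimes F_S$ with $\Phi(\zeta y)=\varepsilon(\zeta)\Phi(y)$. Up to sign, $a(m,s)$ depends only on the ideal $mO_S$, and we often write $a(m)$ or $a(mO_S)$.

An integer-valued theta function is an \emph{eigenfunction modulo $2^J$} if, for square-free $m$ and non-zero $x\in O_S$,
\begin{equation}\label{hecke}
a(mx^2,sx)\equiv b_m(x)\,a(m,s)\pmod{2^J},\qquad
\sum_{j\ge0}b_m(q^j)t^j=\frac{1-\chi_m(q)t}{1-a_qt+\RN q\,t^2},
\end{equation}
where $b_m$ is multiplicative on ideals.

\begin{prop}\label{reduction}
Let $\ell\notin S$ be a prime, let $\BF_{\ell^2}$ be the quadratic extension of its residue field, and let $\theta:A(\BF_{\ell^2})\to\BZ/2^J$ be a homomorphism. There is an eigenfunction $a$ modulo $2^J$ for $S\cup\{\ell\}$ such that
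$$a(m)\equiv\pm2\,\#\mu_2(F_S)\cdot\theta(P(m))\pmod{2^J}$$
for all square-free indices $m$ with $\ell$ inert in $K_m$.
\end{prop}

\begin{proof}
We use the description of supersingular reduction in \cite[\S5]{Zh} and \cite[\S3]{CV}. The supersingular points of $X$ modulo $\ell$ are defined over $\BF_{\ell^2}$. They form, compatibly with the Hecke operators, the class set of the definite algebra $B'$ which agrees with $B$ at all finite places other than $\ell$. The elements of $B_\ell'^0$ of norm $m$ form two orbits under the units, exchanged by $-1$. The cycle $Z(m,s)$ reduces to the cycle defined in the same way by $B'$, with $g^{-1}yg$ in a specified one of these orbits at $\ell$.

Sum an integer lift of $\theta\circ\varphi$ over the latter cycles. This gives a sum of functions of the shape \eqref{theta}. Extend the character in \eqref{sign} at $\ell$ so that it is trivial on the global $-1$, and sum against it over the sign changes of $s$. The result is a theta function with the stated congruence.

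For \eqref{hecke}, let $Z_j$ be the sum of the vertices of the tree at $q$ at which $\pi_q^jy$ is integral. Then $T_qZ_0=Z_1+\chi_m(q)Z_0$ and $T_qZ_j=Z_{j+1}+\RN q\,Z_{j-1}$ for $j\geq1$. Now use $T_q\varphi=a_q\varphi$.
\end{proof}

\section{Theta functions and genus class numbers}

Here we study the exact power of $2$ in an eigenfunction. Fix a unit $u\in O_S^\times$. The graph of a square-free index $m=u\pi_1\cdots\pi_k$ means that of the $\pi_i$.

\subsection{The parity rules}

\begin{thm}\label{rules}
Let $a$ be an eigenfunction modulo $2^J$, and let $m$ range over square-free indices.
\begin{enumerate}
\item[(1)] One has $\ord_2a(m)\ge\min\{J,\ k(m)-\#V_S\}$.
\item[(2)] Suppose that some $m$ has $k(m)\ge1$ and $\ord_2a(m)<J$. Let $\mu$ be the least value of $\ord_2a(m)-k(m)$ over such $m$. For $1\le k(m)<J-\mu$, the parity of $a(m)/2^{k(m)+\mu}$ is a function $f$ of the graph of $m$. It equals $1$ on some graph with at most $\#V_S$ vertices.
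\item[(3)] On graphs with fewer than $J-\mu$ vertices, the following rules hold.
\begin{enumerate}
\item[\rm(R1)] $f(\Gamma)+f(\Gamma^e)=f(\Gamma/e)$.
\item[\rm(R2)] $f(\Gamma)=0$ if $\Gamma$ has at least two vertices, one of which has color $0$ and all symbols $0$.
\item[\rm(R3)] Let $m$ have graph $\Gamma$ with $f(\Gamma)=1$. Let $\pi\nmid m$ be a prime element such that $\#A_{-m}(\BF_\pi)\equiv4\pmod8$. Then $f=1$ on a graph obtained by adding to $\Gamma$ two vertices, each having the color of $\pi$ and its symbols with $\Gamma$.
\end{enumerate}
\end{enumerate}
\end{thm}

\subsection{Galois representations}

Let $q\notin S$. The indices with a given square class at $q$, of valuation $0$ or $1$ there, represent all the indices of one type for $S\cup\{q\}$. The restriction of $a$ to them is again an eigenfunction, with $\Phi_q$ the characteristic function of $L_q$. We call this \emph{restricting at $q$}; the square class is that of the index under consideration. By restricting at finitely many primes, which can be chosen outside any given finite set, we can arrange the following.
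\begin{enumerate}
\item[(i)] There is an idele class character $\omega$ of $2$-power order, unramified outside $S$ and trivial at infinity, which equals $\varepsilon$ on $\mu_2(F_S)$.
\item[(ii)] If the index $m$ under consideration is square-free with $k(m)\ge1$, then no index is a unit.
\end{enumerate}
For (ii), there is at most one unit index $m_0$ up to squares; restrict at a prime where $m/m_0$ is a non-square unit. For (i), let $\mathcal U\subset O_F^\times$ be the group of units congruent to $1$ modulo a high power of the primes of $S$. By Chevalley \cite{Ch}, there is a modulus $\mathfrak m$, prime to any given finite set, such that units congruent to $1$ modulo $\mathfrak m$ lie in $\mathcal U^2$. A unit congruent to $\pm1$ modulo each prime power in $\mathfrak m$ then lies in $\pm\mathcal U$. So $\varepsilon$, extended trivially to the signs at $\mathfrak m$, defines a character of an open subgroup of the idele class group. Extend it and take its $2$-primary part. We arrange (i) whenever we apply the next lemma.

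If a unit $m_0$ is an index, we take $\xi=m_0$ and define
$$\upsilon(m_0x^2,s)=\varepsilon(s/x)\,\chi_{m_0}(xO_S)\,\RN x,$$
with $\upsilon=0$ at all other indices. Write $\chi=\chi_{m_0}(q)$. By \eqref{four}, the polynomial $1-a_qt+\RN q\,t^2$ is congruent to $(1-\chi t)(1-\chi\RN q\,t)$ modulo $4$. Therefore
\begin{equation}\label{unary}
a^\circ:=a-a(m_0,1)\,\upsilon\quad\text{satisfies}\quad a^\circ(m_0)=0,\quad a^\circ(m_0x^2)\in4a(m_0)\BZ+2^J\BZ.
\end{equation}

\begin{lem}\label{galois}
Let $g$ be an integer-valued sum of a theta function and, if $\upsilon$ is defined, a rational multiple of $\upsilon$. For a small open lattice $\mathfrak t=\prod\mathfrak t_v\subset F_S$, put
$$\tilde g(m,s)=\sum_{t\in O_S\cap s\mathfrak t,\ m-t^2\gg0}g\bigl(m-t^2,\ s\sqrt{1-t^2/m}\bigr),$$
where the root is taken near $1$. Then $\tilde g\equiv g\pmod2$, and
\begin{equation}\label{spectral}
\tilde g(m,s)=\omega(s)\sum_i\alpha_i\lambda_i(mO_S).
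\end{equation}
Here the $\alpha_i$ are finitely many constants, and the $\lambda_i$ are Hecke eigensystems of Hilbert modular forms of parallel weight $2$ and central character $\omega$, unramified outside $S$.
\end{lem}

\begin{proof}
The congruence follows by pairing $t$ with $-t$. For the function \eqref{theta}, $\tilde g(m,s)$ counts the vectors of norm $m$ in $L\perp O_S$ with weight $(\Phi\otimes1_{\mathfrak t})(s^{-1}\,\cdot)$. The associated theta series on $\SL_2(\BA)$ is holomorphic of weight $2$ and spherical outside $S$, and $\mu_2(\BA)$ acts on it by $\omega$. Its $m$-th Fourier coefficient at $\diag(s^{-1},s)$ is $|s|^{-2}\tilde g(m,s)$. The same holds for $\upsilon$. For this, use the binary form $m_0x^2+t^2$, the harmonic polynomial $\RN_{F/\BQ}(x)$, and a Schwartz function of $x$ equal to $\frac12\varepsilon\chi_{m_0}(\zeta)$ near each $\zeta\in\mu_2(F_S)$.

An element of type $0$ with even valuations outside $S$ is a square. So the series extends, with central character $\omega$, to $\GL_2(F)\BA^\times\SL_2(\BA)U'$, for some compact open $U'$ which is maximal outside $S$. Extend it by zero to $\GL_2(\BA)$ and decompose it into eigenforms. At $S$ we have $\diag(m,1)\diag(s^{-1},s)=s\diag(\xi,1)$. The formula for the spherical Whittaker functions outside $S$ now gives \eqref{spectral}.
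\end{proof}

Fix $\BC\simeq\overline\BQ_2$. By \cite{Ta} and class field theory, $\lambda_i(p)=\tr\rho_i(\Fr_p)$ for continuous two-dimensional representations $\rho_i$ of $G_{F,S}$. They have a common determinant. Both this determinant and $\omega$ are congruent to $1$ modulo the maximal ideal. We call primes \emph{close} if their Frobenius classes agree in a sufficiently large finite quotient of $G_{F,S}$, depending on $g$. Then \eqref{spectral} has the following consequences, for distinct primes $p,p'\nmid\mathfrak a$ and ideals generated by indices:
\begin{align}
g(\mathfrak ap)&\equiv g(\mathfrak ap')&&\text{if $p,p'$ are close},\label{c1}\\
g(\mathfrak app')&\equiv g(\mathfrak ap^2)+g(\mathfrak a)&&\text{if $p,p'$ are close},\label{c2}\\
g(\mathfrak ap)&\equiv0&&\text{if $\Fr_p$ is close to $1$}.\label{c3}
\end{align}
All three congruences are modulo $2$.

\begin{lem}\label{key}
Let $0\le e<J$ and $j\ge1$. Suppose that, on square-free indices, $\ord_2a(m)\ge e$ for $k(m)=j$ and $\ord_2a(m)>e$ for $k(m)>j$.
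\begin{enumerate}
\item[(1)] For $k(m)=j$, the parity of $a(m)/2^e$ depends only on the graph of $m$.
\item[(2)] Suppose also that $j>\#V_S$, that $\ord_2a(m)\ge e$ for $k(m)=j-1$, and that $\ord_2a(m)\ge e-1$ for $k(m)=j-2$. Then $\ord_2a(m)>e$ for $k(m)=j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Two realizations of a graph are connected by a chain of realizations in which one prime changes at a time. So restrict at $j-1$ of the primes, and arrange (i) and (ii). Then $g=a/2^e$ is integral by \eqref{hecke}, and it is even on products of two primes.

Put $\phi=\sum\alpha_i\tr\rho_i$. The prime indices are those whose Frobenius lies in a certain coset $\mathcal C$ of the closed subgroup generated by squares. For $\gamma\in\mathcal C$ and arbitrary $\gamma'$,
$$\sum_i\alpha_i\tr\rho_i(\gamma\gamma')\tr\rho_i(\gamma')=\phi(\gamma\gamma'^2)+\det\rho_1(\gamma')\,\phi(\gamma).$$
By Chebotarev's theorem, the left side is approximated by the sums \eqref{spectral} at products of two primes. It therefore lies in the maximal ideal, and the reduction of $\phi$ is constant on $\mathcal C$. Thus the last prime may be changed, provided that its symbols at the primes added for (i) and (ii) are also kept. To remove this proviso, choose disjoint sets of added primes for the old prime and for the new one. Then pass through a third prime which agrees with each of them on its own set.

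(2) Restrict at all the primes of $m$ except two, say $p$ and $p'$, and arrange (i) and (ii). Again $a/2^e$ is integral. Replace $p$ by a close prime with the opposite symbol at $p'$; this is possible because $F(\sqrt{\pi_{p'}})$ is ramified at $p'$. By \eqref{c1} and (1), the parity is unchanged by flips.

As $j>\#V_S$, two vertices have the same color. After flips, they have the same symbols with all other vertices. Let $m_0$ be $u$ times the product of the other $j-2$ prime elements. It is an index, and we restrict at its primes. By \eqref{unary}, $g=a^\circ/2^e$ is integral and is even at every $m_0x^2$. Realize the two vertices by close primes. Then \eqref{c2} shows that $g(m)$ is even.
\end{proof}

\subsection{Proof of Theorem \ref{rules}}

\subsubsection*{Parts (1) and (2)}

Let $e_j$ be the minimum of $J$ and of $\ord_2a(m)$ over $k(m)\ge j$. This sequence is non-decreasing, and we claim that it reaches $J$. Suppose instead that $e_j=e<J$ for all $j\ge j_0$. Choose $m$ with $\ord_2a(m)=e$ and $k(m)>j_0+4^{j_0}\#V_S$, and restrict at $j_0$ of its primes. Then $g=a/2^e$ is integral, and the new set $S'$ has $\#V_{S'}=4^{j_0}\#V_S$.

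If a square-free index has enough prime factors, two of them are close. Since $b_m(p)=a_p-\chi_m(p)$ is odd for $p\nmid m$, \eqref{c2} shows that $g$ is even there. (Apply this to each of the finitely many restrictions needed for (i).) So there is a largest number $j$ of prime factors outside $S'$ at which $g$ takes an odd value. By the choice of $m$ we have $j>\#V_{S'}$. This contradicts Lemma \ref{key}(2), and proves the claim.

Now suppose that $e_j<e_{j+1}$ and $j>\#V_S$. By Lemma \ref{key}(2), either $e_{j-1}\le e_j-1$, or $e_{j-1}=e_j$ and $e_{j-2}\le e_j-2$. By induction, $e_j\ge j-\#V_S$ whenever $e_j<e_{j+1}$. By the claim, the same holds whenever $e_j<J$. This is (1).

The first assertion of (2) is Lemma \ref{key}(1) with $e=j+\mu$. For the second, apply Lemma \ref{key}(2) to the least number $j$ of vertices of a graph with $f=1$.

\subsubsection*{Rules (R2) and (R3)}

Let $m_0$ be a square-free index with $k(m_0)\ge1$. Put $e=k(m_0)+\mu$, and restrict at the primes of $m_0$. By \eqref{unary}, $g=a^\circ/2^{e+1}$ is integral. All its prime indices have the same graph, namely that of $m_0$ with an isolated vertex of color $0$ added. So \eqref{c3} gives (R2).

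It follows that $g/2$ is integral too. Take $p,p'$ close to the prime $\pi$ of (R3), and with the same Frobenius on $A_{-m_0}[8]$. By \eqref{c2},
$$\frac{a(m_0pp')}{2^{e+2}}\equiv\frac{a(m_0)}{2^e}\cdot\frac{a_p-\chi_{m_0}(p)(1+\RN p)}4\equiv\frac{a(m_0)}{2^e}\cdot\frac{\#A_{-m_0}(\BF_p)}4\pmod2.$$
This is (R3).

\subsubsection*{Rule (R1)}

We compare $a$ with class numbers, for which the rule follows from R\'edei's method \cite{Re}. For a CM extension $L/F$, let $h(L)$ be the order of the cokernel of $\mathrm{Cl}(F)\to\mathrm{Cl}(L)$.

\begin{lem}\label{redei}
Let $m_1$ be a totally positive prime element of $O_S$. There is a totally positive square-free $d\in O_S$, prime to $m_1$, with the following property. Let $m$ be square-free, of the same type as $m_1$ at $S$ and at the primes of $d$, and put $H(m)=h(K_{dm})/2^{k(d)}$. Then no place of $S$ splits in $K_{dm}$, and $2^{k(m)-1}$ divides $H(m)$. If $k(m)=1$, then $H(m)$ is odd. If $k(m)=2$, then flipping the symbol between its two primes changes the parity of $H(m)/2$.
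\end{lem}

\begin{proof}
Let $\Delta=\prod_{q\in R}\pi_q$ be totally negative, with all finite places of $S$ inert in $L=F(\sqrt\Delta)$. Suppose that $R$ contains a prime $q_0$ of large residue characteristic. Then $h(L)$ is the order of the $S$-class group of $L$, on which conjugation acts by $-1$. For an $S$-unit $x$ of $L$, the root of unity $x/\bar x$ equals $1$, because of the ramification at $q_0$. Hence the primes above $R$ generate a subgroup $(\BZ/2)^{\#R-1}$.

By Hilbert's Theorem 90 and the Hasse norm theorem, this subgroup is the whole $2$-torsion if and only if no non-square $S$-unit is everywhere a local norm. One of its classes is a square if and only if the norm of the corresponding ideal has a generator which is everywhere a local norm. Now omit one generator using $(-\Delta,\Delta)_v=1$, and one place using the product formula. We find that $h(L)/2^{\#R-1}$ is odd if and only if the square matrix of additive Hilbert symbols
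$$\bigl((x,\Delta)_v\bigr)=\begin{pmatrix}M_0&M_1\\M_2&M_3\end{pmatrix}$$
is invertible. Its rows are indexed by a basis of $O_S^\times/O_S^{\times2}$ and by the $\pi_q$ with $q\ne q_0$. Its columns are indexed by $S$ and by $R\setminus\{q_0\}$.

Take $\Delta=-dm_1$ to be the product of $m_1$, of prime elements whose types span $V_S$, and of one more element $\pi_{q_0}$ giving $\Delta$ the required type. Then the rows of $M_1$ are independent, and so are the columns of $M_2$. Flips within $R$ add arbitrary symmetric matrices to $M_3$. Choose the symbols to maximize the rank. If the matrix were singular, a left and a right kernel vector would both have non-zero second component. Some vector $y$ pairs non-trivially with both components, and adding $yy^t$ to $M_3$ would raise the rank. So the matrix is invertible. It is the same for all prime $m$ of the given type.

Finally let $m=\pi_p\pi_{p'}$. The flip adds $yy^t$ to $M_3$, where $y$ is the indicator of $\{p,p'\}$. The determinant changes by that of the matrix in which these two rows are merged, and likewise these two columns. By reciprocity, that is the matrix for $m_1$.
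\end{proof}

Let $\Gamma$ have $j$ vertices. Realize it, restrict at the $j-2$ primes outside $e$, and arrange (i) and (ii). Apply Lemma \ref{redei} to a prime index $m_1$, and restrict further at the primes of $d$, with the square classes of $m_1$. The function $g=a/2^{j-1+\mu}$ is integral. It is congruent to $\epsilon=f(\Gamma/e)\in\{0,1\}$ at primes, and it is even at the other square-free indices.

Now count the pairs of \S\ref{points} of norm $dm$, on a definite algebra which is split outside the set to which the lemma was applied. On square-free indices, the count is a constant multiple of $H(m)$. This extends $H$ to a sum of functions \eqref{theta} with even $\Phi$ and determinant $d$. It satisfies \eqref{hecke} with $1+\RN q$ in place of $a_q$. Hence $g-\epsilon H$ is even at every index, and so
$$\tilde g-\epsilon\tilde H\equiv g-\epsilon H\pmod4.$$
The proof of Lemma \ref{galois} applies to $H$, with central character that of $F(\sqrt d)$. It expresses $\tilde H$ as in \eqref{spectral}, without the factor $\omega(s)$.

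Realize $\Gamma$ by an index generating $pp'$. Replace $p$ by a very close prime, in the same ray class modulo a high power of the primes in the enlarged $S$, but with the opposite symbol at $p'$. We can keep $\omega(s)$ fixed, so $\tilde g$ and $\tilde H$ do not change modulo $4$. By Lemma \ref{redei}, $H/2$ changes parity. Hence $g/2$ changes by $\epsilon$, which is (R1).\qed

\section{Cubes of twists}

We now construct many twists whose quadratic points are not too divisible by $2$.

Choose a totally negative $\delta$ such that $E'=E_\delta$ has root number $-w(E)$. Choose totally negative $\alpha,\alpha'$ such that $A=E_\alpha$ and $A'=E'_{\alpha'}$ have analytic rank at most one and root numbers $-w(E)$ and $-w(E')$. Enlarge $S$ so that $\delta,\alpha,\alpha'$ are units. For square-free $n$ of type $0$, let $Q(n)$ be the quadratic point of $A$ of index $-\alpha n$, and let $Q'(n)$ be that of $A'$ of index $-\alpha'n$. By \eqref{GZ}, $Q(n)$ has infinite order exactly when $E_n$ has analytic rank at most one. The same holds for $Q'(n)$ and $E'_n$.

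Let $K/F$ be a CM extension and $S^+\supset S$ a finite set. A \emph{cube} of dimension $b$ is given by pairwise coprime square-free non-units $n_1,\dots,n_b\in O_S$ which are squares at all places of $S^+$, and whose prime factors split in $K$. Its \emph{vertices} are the $2^b$ products of subsets of the $n_i$.

\begin{thm}\label{cubes}
There is a square-free non-unit $\eta$ of type $0$, with $Q'(\eta)$ of infinite order, and a constant $C$ with the following property. For $K=F(\sqrt{\delta\eta})$, any $S^+$ prime to $\eta$ and any $b$, there is a cube of dimension $b$ such that, at every vertex $n\ne1$, the points $Q(n)$ and $Q'(\eta n)$ have infinite order and
$$i(Q(n))\le k(n)+C,\qquad i(Q'(\eta n))\le k(n)+C.$$
\end{thm}

\subsection{Parity of quadratic points}

Choose $n_0$ with $k(n_0)\ge1$ and $Q(n_0)$ of infinite order. The field $K_0=F(\sqrt{\alpha n_0})$ is ramified at a good prime, so $T_2A\otimes\BQ$ is irreducible over $K_0$. Its Galois image contains homotheties of infinite order \cite{Bo}. Hence the Kummer map $\kappa$ of $Q(n_0)$ has open image in $T_2A$ on the absolute Galois group of $F(A[2^\infty],\sqrt\alpha,\sqrt{n_0})$. For $g$ in that group and a complex conjugation $c$, one has $\kappa((cg)^2)=(1\pm c)\kappa(g)$. So we can choose $\sigma=cg$ with $\kappa(\sigma^2)\ne0$. Choose $\sigma'$ for $A'$ in the same way.

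From now on the color of $\pi$ lies in $\CV=V_S\times\BF_2^2$. It records the type of $\pi$ and the signs by which $\sigma,\sigma'$ act on $\sqrt\pi$. The conditions on $\sigma,\sigma'$ concern fields ramified at finitely many primes, so we may prescribe these signs at all other primes. There are only countably many sets of prime elements defined by a type and finitely many symbols, and each is infinite. We prescribe the signs so that each set contains infinitely many elements with each pair of signs. Then all graphs with colors in $\CV$ can be realized as before.

\begin{prop}\label{limit}
There are a constant $\mu$ and a non-zero function $f$ on graphs of total color $0$, satisfying {\rm(R1)--(R3)} with $m=-\alpha n$, with the following property. If $n$ realizes a graph with $f=1$, then $Q(n)$ has infinite order and $i(Q(n))\le k(n)+\mu$. Likewise there is a function $f'$ for $Q'$.
\end{prop}

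\begin{proof}
Choose distinct primes $\ell_J$ whose Frobenius elements tend to $\sigma$ and agree with $\sigma$ on the $2^J$-division field of $Q(n_0)$. Then $P\mapsto(\Fr^2-1)(2^{-J}P)$ is a homomorphism from $A(\BF_{\ell_J^2})$ to $A[2^J]$. Let $\theta_J$ be its composite with a coordinate which is non-zero on $\kappa(\sigma^2)$.

Apply Theorem \ref{rules}, with $u=-\alpha$, to the eigenfunction of Proposition \ref{reduction}. We obtain $\mu_J$ and $f_J$. The $\mu_J$ are bounded below by $-4\#V_S$, and they are bounded above because of $n_0$. View $f_J$ as a function of $\CV$-colored graphs, by reading the sign of $\sigma$ as the symbol at $\ell_J$ and ignoring the sign of $\sigma'$. It equals $1$ on a graph with at most $4\#V_S$ vertices. So along a subsequence $\mu_J=\mu$ is constant and $f_J$ tends pointwise to a non-zero $f$.

For any given prime elements, the symbols at $\ell_J$ do equal the signs of $\sigma$ when $J$ is large. Thus the rules pass to $f$. Moreover, if $n$ realizes a graph with $f=1$, then $\ord_2\theta_J(Q(n))\le k(n)+\mu<J$ for large $J$ in the subsequence. By our scaling of $\varphi$, the point $Q(n)$ is either zero, or of infinite order and divisible by $2^{i(Q(n))}$. The last assertion follows.
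\end{proof}

\subsection{Proof of Theorem \ref{cubes}}

\subsubsection*{A common graph}

Let $\eta$ realize a graph $\Gamma_\eta$ with $f'(\Gamma_\eta)=1$. Extend the color of $\pi$ by its symbols $[\pi,\pi_h]$ at the primes $\pi_h$ of $\eta$. The prime $\pi$ splits in $K$ if and only if $\pair{\delta,\pi}+\sum_h[\pi,\pi_h]=0$. This defines a subgroup $\CV_0$ of the extended colors, which surjects onto $\CV$. On graphs with colors in $\CV_0$ and total color $0$ we have two functions satisfying (R1) and (R2):
$$f_1(\Gamma)=f(\Gamma),\qquad f_2(\Gamma)=f'(\Gamma_\eta\sqcup\Gamma).$$

The first equals $1$ on some graph, with colors $c_0,\dots,c_k$ say. For the second we use (c). As $K\not\subset F(E[8])$, there is a prime $p\notin S$ split in $K$ with $\#E'_\eta(\BF_p)=\#E(\BF_p)\equiv4\pmod8$. By (R3), $f_2=1$ on a graph with two vertices, of colors $c,c$ say. The colored set $(c,\,c+c_0,\,c_1,\dots,c_k)$ contracts to both of these colored sets. By (R1), it carries graphs $\Gamma_1,\Gamma_2$ with $f_1(\Gamma_1)=f_2(\Gamma_2)=1$.

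Choose $\Gamma_1,\Gamma_2$ to differ on as small a set $I$ of pairs as possible. Among the $2^{\#I}$ graphs obtained by flips in $I$, each $f_j$ equals $1$ only at $\Gamma_j$. So both functions have sum $1$ over these graphs. By (R1), such a sum is $0$ if $I$ contains a cycle, and otherwise it is the value at the contraction of $I$. We conclude that there is a graph $W$ with
$$f_1(W)=f_2(W)=1.$$

\subsubsection*{Three moves}

Let $z$ be a vertex of color $0$. Its symbols are symmetric, and we call $s$ a neighbor of $z$ if $[z,s]=1$. The following moves preserve $f_1$ and $f_2$.
\begin{enumerate}
\item[(M1)] If $z$ has exactly one neighbor, delete $z$.
\item[(M2)] If $z$ has exactly two neighbors, delete $z$ and contract them.
\item[(M3)] If $z$ has exactly three neighbors, delete $z$ and flip the three pairs among them.
\end{enumerate}
To see this, number the neighbors $1,2,3$, let $\Gamma$ be the graph without $z$, and apply (R1) to $z$ and its last neighbor. In the three cases in turn, the value of $f_j$ is
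$$0+f_j(\Gamma),\qquad f_j(\Gamma)+f_j(\Gamma^{12})=f_j(\Gamma/12),\qquad f_j(\Gamma/12)+f_j(\Gamma^{13,23})=f_j(\Gamma^{12,13,23}).$$
Suppose that $s\ne s'$ are joined by a chain of vertices of color $0$ which have no other neighbors. By (M2), the chain may be replaced by the contraction of $\{s,s'\}$ if it has an odd number of vertices, and by the flip of $\{s,s'\}$ if it has an even number.

\subsubsection*{The cube}

Fix a vertex $o$ of $W$. We build a graph divided into blocks $1,\dots,b$. Block $i$ contains a copy $\{s^i:s\in W\}$ of $W$, and we put $[s^i,t^j]=0$ for $i<j$. For each $s^i$, add to block $i$ vertices $p_1,\dots,p_{2i}$ of color $0$, so that $s^i,p_1,\dots,p_{2i}$ is a path. For each such path and each $j<i$, add to block $j$ a vertex of color $0$ with neighbors $o^j,p_{2j-1},p_{2j}$. The added vertices have no other neighbors. Every block has total color $0$.

Consider the union of the blocks $j_1<\dots<j_r$, with $r\geq1$. Remove the vertices of the last kind, by (M3) if the block of their path is present and by (M1) if it is not. The path at $s^i$ is thereby cut at each present $j<i$, and both cut ends are attached to $o^j$. Its last piece disappears by (M1); for $i=j_1$ this is the whole path. Its middle pieces are even chains, which only flip pairs $\{o^j,o^{j'}\}$. For $i>j_1$, its first piece is an odd chain, which contracts $s^i$ with $o^{j_1}$.

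Thus all later copies of $W$ are merged into $o^{j_1}$. This absorbs the flips, and it changes neither the color of $o^{j_1}$ nor its symbols with the first copy. What remains is $W$. So $f_1=f_2=1$ on every non-empty union of blocks.

Realize the whole graph by prime elements which are unit squares at $S^+\setminus S$, and let $n_i$ be the product over block $i$. Proposition \ref{limit} gives the theorem.\qed

\section{Ring class deformations}

This section passes from the vertices $n\neq1$ of a cube to the vertex $1$. Let $K/F$ be a CM extension with $w(E/K)=-1$, ramified at some prime outside $S$. Assume that the primes above $S$ generate its class group. Cubes are taken with $S^+=S$, and $y_n\in E_n(K)$ is the point of \S\ref{points} for $A=E$.

\begin{thm}\label{missing}
Suppose that there are a constant $C$ and cubes of arbitrarily large dimension with the following properties: $r_2(E_n/K)=1$ at every vertex, and at every vertex $n\ne1$ the point $y_n$ has infinite order and $i(y_n)\le2k(n)+C$. Then $y_1$ has infinite order.
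\end{thm}

\subsection{Selmer complexes}

Put $T=T_2E$. The representation $T\otimes\BQ$ is absolutely irreducible over $K$. For finite $v\mid S$, let $L_v\subset H^1(K_v,T)$ be $N$ times the Kummer image, where $N$ is a fixed power of $2$ making all the $L_v$ torsion-free.

Let $\Sigma$ consist of $S$ and a non-empty finite set of primes split in $K$. Let $R$ be the group ring over $\BZ_2$ of a finite abelian $2$-group. Let $\Psi:G_{K,\Sigma}\to R^\times$ be a ring class character which is trivial at the places above $S$. Form the Selmer complex \cite{Ne2} of $T\otimes\Psi$, with the condition $L_v\otimes R$ above $S$ and no condition above $\Sigma\setminus S$. It is perfect and commutes with base change. By Poitou--Tate duality and the Euler characteristic formulas, its residual cohomology lies in degrees $1$ and $2$, with equal dimensions. So it is given by a square matrix $M$ over $R$. By Kummer theory and Shapiro's lemma, $N$ times the point of conductor $\prod_{q\in\Sigma\setminus S}q$ gives a column vector $z\in\ker M$.

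Suppose that $\Psi$ is unramified at $q=\mathfrak q\bar{\mathfrak q}\in\Sigma\setminus S$, and put $X=\Psi(\Fr_{\mathfrak q})$. Let $M_0,z_0$ belong to $\Sigma\setminus\{q\}$. The localization triangle and \eqref{norm} allow us to take
\begin{equation}\label{block}
M=\begin{pmatrix}M_0&*\\0&D_q\end{pmatrix},\qquad z=\begin{pmatrix}h_qz_0\\0\end{pmatrix},
\end{equation}
where $h_q=a_q-X-X^{-1}$, and $D_q$ is the direct sum of the two operators $X^{\pm1}\Fr_q/\RN q-1$ on $T\otimes R$.

\subsubsection*{Auxiliary primes}

Let $K_\infty$ be generated over $K^{\rm ab}$ by the $2$-power roots of all elements of $K$. There is a $\gamma_0\in G_K$ which fixes $K_\infty$ and acts on $T$ as $\exp Y$, with $Y\in\mathfrak{sl}_2$ small and invertible. Indeed, choose $\gamma\in[G_K,G_K]$ acting semisimply with infinite order, and $\tau$ acting by a scalar $t_0$ of infinite order. Then a power of $\tau\gamma\tau^{-1}\gamma^{-t_0^2}$ will do, where $t_0^2$ is lifted to $\widehat\BZ$.

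Let $\lambda_j$ be a prime of $K$ of degree one which splits in the field of all $2^j$-th roots of $S'$-units, for some $S'\supset S$. The power residue symbol of $x/\bar x$ at $\lambda_j$ defines a ring class character $\psi_j:G_K\to\BZ/2^j$. It is totally ramified at $\lambda_j$ and $\bar\lambda_j$, unramified elsewhere, and trivial above $S'$.

Fix a non-principal ultrafilter on the set of $j$. An \emph{auxiliary prime} is a sequence $\lambda=(\lambda_j)$ of this kind whose limiting Frobenius on $T$ has no eigenvalue $\pm1$. To \emph{adjoin} it, put the prime below $\lambda_j$ in $\Sigma$ and multiply $\Psi$ by $(1+t)^{\psi_j}$, with a new variable $t$. For each finite quotient of $R[[t]]$ take the ultraproduct over $j$ of the cochain complexes, and then take the inverse limit over the quotients; compare \cite{Sw}. Several auxiliary primes are adjoined in the same way.

The residual cohomology has bounded dimension, so minimal matrices $M$ and the vectors $z$ converge along the ultrafilter. Base change, \eqref{block}, cup products, duality and the reciprocity law hold at each finite level, hence in the limit. The local complex at $\lambda$ becomes the Koszul complex of Frobenius and of a generator of inertia. A limit $1$-cochain is a bounded function on $\mathbf G=\prod_jG_K$. By Chebotarev's theorem, the Frobenius of a new sequence can be made to agree with any given element of $\mathbf G$ on finitely many such functions.

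\subsubsection*{The element $U$}

Call a prime ideal of the coefficient ring \emph{good} if the local complexes above $\Sigma\setminus S$ are acyclic there. The conjugate $\bar z$ is a class for $T\otimes\Psi^{-1}$, the Tate dual of $T\otimes\Psi$, and the $L_v$ are isotropic. So, after localization at a good prime, global duality turns $\bar z$ into a row vector $z^*$ with $z^*M=0$. If the ring is a domain and $M$ has generic corank at most one, define $U$ in the fraction field by
\begin{equation}\label{U}
z\,z^*=U\cdot\adj M.
\end{equation}
It is well defined up to a unit. It is regular, and compatible with specialization, at every good prime where $M$ has corank at most one. In the situation of \eqref{block},
\begin{equation}\label{euler}
U=U_0\,h_q^2/\det D_q.
\end{equation}
At an auxiliary prime $\RN q$ tends to $1$, so $\det D_q=h_q^2$. Thus adjoining an auxiliary prime and then setting its variable equal to $0$ leaves $U$ unchanged up to a unit.

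Fix a cube as in Theorem \ref{missing}. Choose an auxiliary prime $\lambda$ with $S'=S$, whose Frobenius agrees with $\gamma_0$ on $T$ and on the $2$-power roots of $S$-units. We also require it to move $\sqrt{\varpi/\bar\varpi}$ for a generator $\varpi$ of each prime $\mathfrak q$ of $K$ dividing $n_1\cdots n_b$. These conditions are independent by ramification, and they make $\psi(\Fr_{\mathfrak q})$ odd.

For a vertex $n$, start from the character of $K(\sqrt n)$, with $\Sigma$ consisting of $S$ and the primes of $n$, and adjoin $\lambda$. The coefficient ring is $\Lambda=\BZ_2[[t]]$. The prime $(t)$ is good, and the corank there is $r_2(E_n/K)=1$. So \eqref{U} defines an element $U_n$, regular at $t=0$.

\begin{prop}\label{central}
If $y_n$ is torsion, then $U_n(0)=0$. If $n\ne1$ and $y_n$ has infinite order, then
$$\ord_2U_n(0)\le2i(y_n)-4k(n)+2\ord_2N+3.$$
\end{prop}

\begin{prop}\label{regular}
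One has $U_n\in\Lambda[1/2]$.
\end{prop}

\subsection{Proofs of Propositions \ref{central} and \ref{regular}}

\subsubsection*{Proof of Proposition \ref{central}}

At $t=0$, the class $z$ is a multiple of the Kummer class of $y_n$. This gives the first assertion. For the second, remove $\lambda$ by \eqref{euler}. Then $M$ is a matrix of corank one over $\BZ_2$, with cokernel $H^2$. Its adjugate is $\#H^2_{\rm tor}$ times the product of primitive vectors in its right and left kernels. Both vectors give integral Selmer classes. Hence
$$\ord_2U_n(0)\le2i(Ny_n)-\ord_2\#H^2_{\rm tor}.$$
At each of the $2k(n)$ primes of $K$ dividing $n$, the local $H^2$ is $(\BZ/2)^2$. By Poitou--Tate duality, the map from $H^2$ to the sum of these groups has a cokernel with at most two generators. So $H^2$ needs at least $4k(n)-2$ generators, and $\ord_2\#H^2_{\rm tor}\ge4k(n)-3$.\qed

\subsubsection*{Proof of Proposition \ref{regular}}

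Adjoin a second auxiliary prime, with Frobenius $\gamma_0$. It suffices to show that the resulting $U$ has no polar divisor on $\mathrm{Spec}\,\BZ_2[[t_1,t_2]][1/2]$. It is regular at the origin, so neither $t_1=0$ nor $t_2=0$ is polar. It is therefore enough to prove regularity at each closed point $\mathfrak p\ne(-2,-2)$ with $t_1t_2\ne0$. Such a point is good. We will adjoin further primes until the entries of $\adj M$ have no common factor there.

Let $\kk$ be the residue field of $\mathfrak p$, or any finite extension of it. Let $\rho$ and $\bar\rho$ be the specializations of $T\otimes\Psi$ and $T\otimes\Psi^{-1}$. Let $H$ be the kernel of $M$ over $\kk$. It embeds in $H^1(\mathbf G,\rho)$, because $\rho$ has no invariants at the finite places above $S$. We may assume that $r=\dim H\ge2$.

\medskip\noindent\emph{Step 1. The obstruction to lifting a class.}
Represent $H$ linearly by cocycles. For $x,x'\in H$, put $y=\bar x'$. All local invariants of $x\cup y$ vanish, and the $\Sigma$-class group is trivial. So $x\cup y=dc$ for a cochain $c$ unramified outside $\Sigma$, which we choose bilinearly in $x,x'$.

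Adjoin auxiliary primes $\lambda^{(i)}$, with characters $\psi^{(i)}$ trivial above $\Sigma$ and Frobenius elements $\gamma_i\in\mathbf G$ fixing $K_\infty$. The point $(\mathfrak p,0)$ is good, and the kernel there is still $H$. Suppose that $x$ lifts to a Selmer class $x+\epsilon x_1$ for $\rho\otimes(1+\epsilon\psi)$, where $\epsilon^2=0$ and $\psi=\sum u_i\psi^{(i)}$ with $u_i\in\kk$. Then $dx_1=-\psi\cup x$, so $x_1\cup y-\psi\cup c$ is a cocycle.

Its invariants above the old $\Sigma$ vanish, since $\psi$ is trivial there and $x_1,y$ lie in orthogonal subspaces. At $\lambda^{(i)}$ we have $x=dx_0$ with $x_0=(\gamma_i-1)^{-1}x(\gamma_i)$, and $y$ is a coboundary. So the local class is that of $\psi\cup(x_0\cup y-c)$, whose second factor is an unramified cocycle. With a suitable normalization, the invariant is $u_i\bigl(\pair{x_0,y(\gamma_i)}-c(\gamma_i)\bigr)$, where $\pair{\ ,\ }$ is now the Weil pairing. The invariant at $\bar\lambda^{(i)}$ is found by conjugation, which sends $\psi$ to $-\psi$. The reciprocity law gives $\sum u_i\beta_{\gamma_i}(x,x')=0$, where
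$$\beta_\gamma(x,x')=\pair{(\gamma-1)^{-1}x(\gamma),\bar x'(\gamma)}-\pair{(\gamma-1)^{-1}\bar x(\gamma),x'(\gamma)}-c(\gamma)+\bar c(\gamma).$$

\medskip\noindent\emph{Step 2. The span of the $\beta_\gamma$ contains all alternating forms.}
Let $g\in\mathbf G$ fix $K_\infty$ and act trivially on $T$, and take $\gamma=g\gamma_0^{2^s}$. Since $c$ is bounded, $2^s\beta_\gamma$ tends, as $s\to\infty$, to
\begin{equation}\label{alt}
\pair{Y^{-1}x(g),\bar x'(g)}-\pair{Y^{-1}x'(g),\bar x(g)}.
\end{equation}
Here we used that $\pair{Y^{-1}\cdot,\cdot}$ is symmetric. So these alternating forms lie in the span.

Some inertia element at one of the first two auxiliary primes acts on $\rho$ and $\bar\rho$ by distinct, mutually inverse scalars. Hence these absolutely irreducible representations are not isomorphic. By Sah's lemma, $H$ and $\bar H$ restrict injectively to $\mathbf G_1=\ker(\rho\oplus\bar\rho)$. It follows that, for a basis $e_1,\dots,e_r$ of $H$, the vectors $(e_i(g'),\bar e_i(g'))_i$ with $g'\in\mathbf G_1$ span $\rho^r\oplus\bar\rho^r$. They form an additive group, so they are Zariski dense.

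The commutator $g=[\gamma_0,g']$ is of the kind required above, and its vector is obtained from that of $g'$ by applying the invertible map $\gamma_0-1$. The entries of \eqref{alt} above the diagonal are linearly independent polynomials in this vector. So the forms \eqref{alt} span all alternating forms.

\medskip\noindent\emph{Step 3. Conclusion.}
Choose finitely many $\gamma_i$, and a subspace $W$ of vectors $u=(u_i)$, such that $u\mapsto\sum u_i\beta_{\gamma_i}$ maps $W$ isomorphically onto the alternating forms. Over the completed local ring at $(\mathfrak p,0)$, reduce $M$ to an $r\times r$ matrix with entries in the maximal ideal. Let $M'(u)$ be its derivative in the direction $u\in W$. By Step 1, $\ker M'(u)$ lies in the kernel of the corresponding form.

If $r$ is even, some $M'(u)$ is invertible. Then $\det M\ne0$, so $z=0$ and $U=0$. If $r$ is odd, the alternating forms of corank at least two have codimension three. Suppose that the entries of $\adj M$ had a common non-unit factor. Its initial form along $W$ would divide $\adj M'(u)$, so $M'(u)$ would have corank at least two on a hypersurface of $W$. This is impossible. The local ring is factorial, so \eqref{U} shows that $U$ is regular at $(\mathfrak p,0)$. Setting the new variables equal to $0$ finishes the proof.\qed

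\subsection{Proofs of Theorems \ref{missing} and \ref{main}}

\subsubsection*{Proof of Theorem \ref{missing}}

Let $G=\mathrm{Gal}(K(\sqrt{n_1},\dots,\sqrt{n_b})/K)$. Its characters are the vertices of the cube, and a subscript $n$ denotes specialization. Start from the tautological character with values in $\BZ_2[G]$, with all primes of the cube in $\Sigma$, and adjoin $\lambda$. Apply \eqref{block} at the vertex $1$ and lift the bases to $\Lambda[G]$. We get
$$M=\begin{pmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{pmatrix}.$$
At the vertex $1$, the block $M_{11}$ is the matrix defining $U_1$, while $M_{21}=0$ and $M_{22}=\bigoplus_qD_q$. At this vertex and $t=0$, the cokernel of $M_{11}$ has rank one. By the localization triangle at $\lambda$, its torsion has order at most $2^c$, where $c$ depends only on $E,K,S,N,\gamma_0$. So some entry $(i,j)$ of $\adj M_{11}$ has valuation at most $c$ there.

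Let $\CO$ be the ring of series $\sum_{l\in\BZ}c_lt^l$ over $\BZ_2$ with $c_l\to0$ as $l\to-\infty$. The ring $\CO[G]$ is local, with residue field $\BF_2((t))$. Over this field $T$ is trivial, and $\Psi$ is non-trivial at each place above $\Sigma\setminus S$. So the corresponding prime is good, and $z^*$ is defined over $\CO[G]$. As the $\psi(\Fr_{\mathfrak q})$ are odd, at every vertex $M_{22}$ is congruent modulo $2$ to $t$ times an invertible matrix over $\Lambda$. Define elements of $\CO[G]$ by
\begin{align*}
\CF&=\adj(M_{11}-M_{12}M_{22}^{-1}M_{21})_{ij},\\
\CG&=\frac{z_iz_j^*}{\det M_{22}}\prod_{q\mid n_1\cdots n_b}\Bigl(1+\frac{1+\sigma_q}2\Bigl(\frac{\det D_q}{h_q^2}-1\Bigr)\Bigr).
\end{align*}
Here $\sigma_q\in G$ generates inertia at $q$, and $D_q,h_q$ are formed with any Frobenius lift. The factors in the product are integral, because $h_q$ is a unit and $\det D_q\equiv h_q^2\pmod2$. At a vertex $n$, they cancel the factors \eqref{euler} for $q\nmid n$. The upper left block of \eqref{U} therefore gives, after changing $U_n$ by a unit of $\Lambda$,
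\begin{equation}\label{FG}
\CG_n=U_n\,\CF_n.
\end{equation}
At every vertex $M_{21}\equiv0\pmod2$, so $\CF_n$ is a power series in $t$ and $2/t$. Thus its coefficient of $t^{-l}$ is divisible by $2^l$. Also $\CF_1$ lies in $\Lambda$, and its constant term has valuation at most $c$.

Fix $e>2c$. We claim that, if $b$ is large in terms of $e$, there is a vertex $n\ne1$ at which the constant term of $\CG$ and the coefficients of $t^0,\dots,t^{-e}$ in $\CF$ agree modulo $2^e$ with their values at $1$. Indeed, each of these lies in $\BZ_2[G]$. The $l$-th generator of $G$ takes the value $1-2x_l$, where $x_l\in\{0,1\}$ is the exponent of $n_l$. So each is, modulo $2^e$, a multilinear polynomial of degree less than $e$ in the $x_l$. By Ramsey's theorem there are $4^e$ variables on which all these polynomials are symmetric. Set those variables equal to $1$ and the others equal to $0$. The claim follows because $2^e\mid\binom{4^e}{l}$ for $0<l<e$.

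For this $n$, the coefficients of $\CF_n$ of negative degree vanish modulo $2^e$, and its constant term has valuation at most $c$. By Proposition \ref{regular} and \eqref{FG}, both $U_n$ and $U_1$ lie in $2^{-c}\Lambda$. Comparing constant terms in \eqref{FG} now gives
$$U_n(0)\equiv U_1(0)\pmod{2^{e-2c}}.$$
By Proposition \ref{central}, $\ord_2U_n(0)\le2C+2\ord_2N+3$. Taking $e-2c$ larger than this bound, we get $U_1(0)\ne0$. So $y_1$ has infinite order.\qed

\subsubsection*{Proof of Theorem \ref{main}}

Let $r=r_2(E/F)\le1$, so that $w(E)=(-1)^r$. Take $\eta$ and $K$ from Theorem \ref{cubes}, and choose $S^+$ prime to $\eta$ so that the primes above it generate the class group of $K$. The twist of $E$ by $K$ is $E'_\eta$. Since $Q'(\eta)$ has infinite order, this twist has rank $1-r$ and finite $\Sha$. Hence $r_2(E/K)=1$.

Let $n\ne1$ be a vertex of one of the cubes of Theorem \ref{cubes}. In the same way, $E_n$ and $E'_{\eta n}$ have analytic and Mordell--Weil ranks $r$ and $1-r$, and finite $\Sha$. So $r_2(E_n/K)=1$ and $y_n$ has infinite order. By \eqref{GZ}, the ratio
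$$\widehat h(y_n)\big/\bigl(\widehat h(Q(n))\,\widehat h(Q'(\eta n))\bigr)$$
is independent of $n$ and of the cube.

After tensoring with $\BQ$, one of $Q(n),Q'(\eta n)$ lies in the same line as $y_n$, namely the Mordell--Weil line of whichever of $E_n,E'_{\eta n}$ has rank one. The other lies in the fixed line of whichever of $A,A'$ has rank one. A quadratic extension enlarges the Mordell--Weil lattice in such a line by an index of at most $2$. Therefore
$$i(y_n)=i(Q(n))+i(Q'(\eta n))+O(1)\le2k(n)+O(1),$$
uniformly in the cube.

Theorem \ref{missing}, applied with $S^+$, shows that $y_1$ has infinite order. So $L'(E/K,1)\ne0$ and $\Sha(E/K)$ is finite. It follows that $\Sha(E/F)$ is finite and that $E(F)$ has rank $r$. The analytic rank of $E/F$ is at most one and has the parity of $r$, so it equals $r$.\qed

\end{document}
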